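\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rmint}{int}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\title{A barrier Newton method and matching running-time lower bounds\\ for nonconvex quadratic and cubic programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast an approximate Karush--Kuhn--Tucker (KKT) point of a nonconvex quadratic or cubic program can be computed when any polynomial dependence on the input length $L$ is allowed. We first propose a barrier Newton method that finds an $\epsilon$-KKT point of a cubic polynomial over a convex body in $\cO(\epsilon^{-1})$ iterations. This improves the bound $\cO(\epsilon^{-3/2})$ of existing barrier methods and extends Ye's 1998 bound for quadratic programming to degree three. We then show that the exponent is optimal, assuming the strong exponential time hypothesis, indistinguishability obfuscation and an injective pseudorandom generator. Specifically, for every $\eta>0$, no algorithm finds an $\epsilon$-KKT point of a box-constrained quadratic program in time $L^{\cO(1)}\epsilon^{-1+\eta}$, and none finds a point with projected gradient residual $\epsilon$ in time $L^{\cO(1)}\epsilon^{-2+\eta}$. Under these assumptions, Ye's method, the projected gradient method, and best-response dynamics in common-payoff polymatrix games thus all have the best possible exponent of $1/\epsilon$.
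\end{abstract}

\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{prob}
\min_x\{f(x):x\in\cX\},
\end{equation}
where $f$ is a possibly nonconvex polynomial of degree at most three, given by its coefficients, and $\cX\subset\R^n$ is a compact convex set with nonempty interior. The basic example is quadratic programming (QP) over $\cX=[0,1]^n$. We seek the smallest exponent $a$ for which an $\epsilon$-KKT point of \eqref{prob}, defined in Section~\ref{sec:opt}, can be found in time $L^{\cO(1)}\epsilon^{-a}$, where $L$ is the length of the input.

The complexity of local solutions of nonconvex QP is among the open questions of Pardalos and Vavasis \cite{PV92}. Gradient-type methods take $\cO(\epsilon^{-2})$ steps \cite{V93}. Ye \cite{Ye98} gave an interior-point method whose running time is proportional to $\epsilon^{-1}$ up to logarithmic factors, and we know of no later improvement of this exponent. Interior-point methods have since been developed for general objectives with a Lipschitz Hessian, under sign constraints \cite{HLY19,OW21}, conic constraints \cite{HL23} and general convex constraints \cite{DS24}. They take $\cO(\epsilon^{-3/2})$ iterations up to logarithmic factors, which is also the best bound we know of for \eqref{prob} with cubic $f$. Without constraints, a Lipschitz third derivative yields the exponent $4/3$ \cite{HZ26,H18}, and a cubic can be minimized efficiently over the region where it is convex \cite{Z26}.

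Much less is known from below. Oracle lower bounds such as \cite{CDHS20} do not apply, because the algorithm sees all of $f$. Following work on continuous local search \cite{HY17} and on polynomials of degree five \cite{BR21}, Fearnley, Goldberg, Hollender and Savani \cite{FGHS24} proved that finding a KKT point of a box-constrained QP is complete for the class CLS. Programs with polynomially bounded coefficients and related games are studied in \cite{DFI26,APY26}. CLS-hardness is evidence against a running time polynomial in $\log(1/\epsilon)$. It leaves open whether Ye's $\epsilon^{-1}$ can be replaced by, say, $\epsilon^{-1/2}$ or $\epsilon^{-1/100}$.

Our upper bound draws on the barrier-augmented Lagrangian method of He, Huang and Lu \cite{HHL23}. That method combines Newton and negative curvature steps in the local norm of a barrier with a quadratic penalty on equality constraints, whose scaled residuals estimate the multipliers. We use the first ingredient to obtain an algorithm, and the second resembles the penalty in our matching lower bound. The paper makes the following contributions.

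\begin{itemize}
\item We propose a barrier Newton method that finds an $\epsilon$-KKT point of \eqref{prob}, together with a second-order guarantee, in $\cO(\epsilon^{-1})$ iterations (Theorem~\ref{thm:iter}). The bound is affine invariant and involves no Lipschitz constant.
\item We give an unconditional reduction from the problem of following a verifiable line of length $T$ to box-constrained QP with $1/\epsilon$ almost linear in $T$ (Theorem~\ref{thm:red}).
\item Under Assumption~\ref{asp}, we determine the optimal exponent for both quadratic and cubic programs over a box. It is $1$ for $\epsilon$-KKT points and $2$ for the projected gradient residual. It is also $1$ for mixed $\epsilon$-Nash equilibria of common-payoff polymatrix games (Theorems~\ref{thm:time} and~\ref{thm:low}). We are not aware of an earlier running-time lower bound with an explicit positive exponent for any of these problems.
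\end{itemize}

Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:opt} introduces approximate optimality conditions. Section~\ref{sec:alg} presents the barrier Newton method. Section~\ref{sec:low} presents the reduction and the lower bounds. The proofs are collected in Section~\ref{sec:proof}, and Section~\ref{sec:end} concludes.

\section{Notation and preliminaries}\label{sec:pre}

We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the Euclidean and maximum norms, $[t]_+=\max\{t,0\}$, and $\|u\|_A=(u^TAu)^{1/2}$ for $A\succ0$. Scalar functions act on vectors entrywise. The letter $C$ denotes a positive absolute constant that may change from one occurrence to the next.

The set $\cX$ is assumed to have a $\vartheta$-self-concordant barrier $B$ with $\vartheta\ge1$. For $x\in\rmint\cX$, let $\|u\|_x=\|u\|_{\nabla^2B(x)}$ and let $\|\cdot\|_x^*$ be the dual norm. The following facts are contained in \cite[Theorems 4.1.5--4.1.8 and 4.2.4]{N04}.

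\begin{lemma}\label{lem:bar}
Let $x\in\rmint\cX$, $u\in\R^n$ and $t=\|u\|_x$.
\begin{enumerate}[{\rm(i)}]
\item If $t<1$, then $x+u\in\rmint\cX$ and $(1-t)^2\nabla^2B(x)\preceq\nabla^2B(x+u)\preceq(1-t)^{-2}\nabla^2B(x)$.
\item If $t\le1/2$, then $B(x+u)\le B(x)+\nabla B(x)^Tu+t^2$.
\item If $x+u\in\rmint\cX$, then $(\nabla B(x+u)-\nabla B(x))^Tu\ge t^2/(1+t)$.
\item If $x+u\in\cX$, then $\nabla B(x)^Tu\le\vartheta$.
\end{enumerate}
\end{lemma}

A \emph{box instance} of \eqref{prob} has $\cX=[0,1]^n$, a rational tolerance $\epsilon\in(0,1)$, and rational coefficients whose absolute values sum to at most one. Its binary length is denoted by $L\ge n$. Running times count bit operations.

Our lower bounds start from the following promise problem, due to \cite{AKV04,BPR15}.

\begin{definition}[{\bf sink of a verifiable line}]
An instance of {\rm SVL} consists of a power of two $T$, a string $\ell_0\in\{0,1\}^m$, and {\rm NAND} circuits $\mathsf S$ and $\mathsf V$. It is promised that there are labels $\ell_1,\dots,\ell_T\in\{0,1\}^m$ such that, for $0\le t<T$,
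\[
\mathsf S(t,\ell_t)=\ell_{t+1},\qquad \mathsf V(t,\ell)=1\iff\ell=\ell_{t+1}.
\]
The task is to find $\ell_T$. The size $s$ is the total number of wires (inputs and gates) of the two circuits.
\end{definition}

\section{Approximate optimality conditions}\label{sec:opt}

A point $x\in\cX$ is a KKT point of \eqref{prob} if $-\nabla f(x)$ is normal to $\cX$ at $x$. We use the two usual measures of the violation of this condition.

\begin{definition}[{\bf $\epsilon$-KKT point and residual}]
For $x\in\cX$, let
\[
\gap(x)=\max_{y\in\cX}\nabla f(x)^T(x-y),\qquad \res(x)=\|x-\Pi_{\cX}(x-\nabla f(x))\|_\infty,
\]
where $\Pi_\cX$ is the Euclidean projection. We call $x$ an $\epsilon$-KKT point if $\gap(x)\le\epsilon$.
\end{definition}

\begin{remark}\label{rem:meas}
\begin{enumerate}[{\rm(i)}]
\item On a polytope, linear programming duality identifies $\gap(x)$ with the smallest complementarity gap over all feasible multipliers. This is the measure of \cite{Ye98}, where it is divided by the range of $f$. That range is at most one for a box instance, so our lower bounds also hold for the relative measure.
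\item On $[0,1]^n$, let $\delta_i=x_i$ if $\partial_if(x)\ge0$ and $\delta_i=1-x_i$ otherwise. Then
\begin{equation}\label{boxmeas}
\gap(x)=\sum_i\delta_i|\partial_if(x)|,\qquad\res(x)=\max_i\min\{\delta_i,|\partial_if(x)|\}\le\sqrt{\gap(x)}.
\end{equation}
\item A multilinear quadratic $f$ defines a common-payoff polymatrix game, in which player $i$ picks $a_i\in\{0,1\}$ and everyone pays $f(a)$. A point $x\in[0,1]^n$ is a mixed profile, and the regret of player $i$ is $\delta_i|\partial_if(x)|$. An $\epsilon$-Nash equilibrium is therefore an $n\epsilon$-KKT point. For a box instance, best responses that gain more than $\epsilon$ reach a pure $\epsilon$-Nash equilibrium within $1/\epsilon$ moves.
\end{enumerate}
\end{remark}

For $\mu>0$, consider the barrier function
\begin{equation}\label{phi}
\phi(x)=f(x)/\mu+B(x).
\end{equation}
Its approximate stationary points are approximate KKT points, as we verify in Section~\ref{sec:pf3}.

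\begin{lemma}\label{lem:gap}
If $x\in\rmint\cX$ and $\|\nabla\phi(x)\|_x^*\le1$, then $\gap(x)\le4\vartheta\mu$.
\end{lemma}

\section{A barrier Newton method for cubic programming}\label{sec:alg}

To obtain $\cO(1/\mu)$ iterations, we need to decrease $\phi$ by an absolute constant in each of them. The obstacle is the constant tensor $\cT=\nabla^3f/\mu$. Its size in the local norm of $B$ can be of order $1/\mu$, which forces short steps in the methods of \cite{HHL23,HL23}. At an iterate $x$ we therefore work with
\begin{equation}\label{HA}
H=\nabla^2B(x),\qquad A=\nabla^2f(x)/\mu+4H.
\end{equation}
Unless $A\succ H$, a negative curvature step is available. If $A\succ H$, we measure steps in the norm of $A$. We call a triple $(a,b,c)$ of nonzero vectors a \emph{witness} if
\[
|\cT[a,b,c]|\ge200\,\|a\|_A\|b\|_A\|c\|_A.
\]
Since a cubic form is odd, any witness gives a constant decrease of $\phi$. As long as no witness appears, Newton steps behave as if $\phi$ were self-concordant. We apply them to the proximal function $p$, with the notation
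\[
p(u)=\phi(x+u)+\tfrac32\|u\|_x^2,\qquad d(u)=-A^{-1}\nabla p(u),\qquad\lambda(u)=\|d(u)\|_A.
\]
Note that $\nabla^2p(0)=A$. Turning the failure of a convex method into descent is the principle of \cite{CDHS17,H18}, and descent along a large third derivative appears in \cite{AG16}. The inner loop below is closest to the unconstrained proximal Newton method of He and Zhang \cite{HZ26}, which also uses the norm of a regularized Hessian.

\medskip
\noindent\textbf{Algorithm 1} (a barrier Newton method for problem \eqref{prob}).\\
\textbf{Input:} $x^0\in\rmint\cX$ and $\epsilon>0$. Set $\mu=\epsilon/(5\vartheta)$, $\beta=10^{-3}$ and $x=x^0$. Every move of $x$ ends an iteration and returns to step 1. ``Best'' refers to the value of $\phi$.
\begin{enumerate}
\item If $A\not\succ H$, pick $v$ with $v^T(A-H)v\le0$ and $\|v\|_x\in[1/4,1/2]$. Move to the best of $x\pm v$.
\item If $\lambda(0)>\beta/3$, let $v$ be a positive multiple of $d(0)$ with $\|v\|_A\in[\beta/6,\beta/3]$. If $(v,v,v)$ is a witness, go to step 4 with it. Otherwise move to $x+v$.
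\item Set $u^0=0$. For $j=0,1,\dots$:
\begin{enumerate}[(a)]
\item If $\|\nabla\phi(x+u^j)\|_x^*\le3/4$, test whether $A+\cT[u^j]\succ0$. If so, output $x+u^j$ and stop. If not, pick $v\ne0$ with $v^T(A+\cT[u^j])v\le0$ and go to step 4 with $(u^j,v,v)$.
\item Pick $h^j$ with $\|h^j-d(u^j)\|_A\le\lambda(u^j)/10$ and set $u^{j+1}=u^j+h^j$. If $\lambda(u^{j+1})>\lambda(u^j)/2$, go to step 4 with $((u^j+u^{j+1})/2,\,h^j,\,d(u^{j+1}))$.
\end{enumerate}
\item Rescale the given vectors $a,b,c$ to have $A$-norms in $[1/7,1/6]$. Move to the best of the points $x+\theta(\pm a\pm b\pm c)$ with $\theta\in\{1/2,1\}$.
\end{enumerate}

\subsection{Iteration complexity and running time of Algorithm 1}

The two theorems below are proved in Section~\ref{sec:pf4}.

\begin{theorem}[{\bf Complexity of Algorithm 1}]\label{thm:iter}
Let $\Delta=\max_\cX f-\min_\cX f$.
\begin{enumerate}[{\rm(i)}]
\item Algorithm 1 stops after $\cO(1+\vartheta\Delta/\epsilon+B(x^0)-\min B)$ iterations.
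\item Its output $y$ satisfies $\gap(y)\le\epsilon$ and $\nabla^2f(y)\succeq-\epsilon\nabla^2B(y)$.
\item Each iteration uses $\cO(1)$ function and Hessian evaluations and matrix factorizations, and $\cO(\log(2+\vartheta\Delta/\epsilon))$ gradient evaluations and triangular solves.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\bf Running time on a box}]\label{thm:time}
For box instances of degree at most three, an $\epsilon$-KKT point can be found deterministically in time $L^{\cO(1)}\epsilon^{-1}$, and a point with $\res(x)\le\epsilon$ in time $L^{\cO(1)}\epsilon^{-2}$.
\end{theorem}

The second exponent is classical, as it is attained by the projected gradient method.

\section{A penalty reduction and lower bounds for quadratic programming}\label{sec:low}

Fix an SVL instance of size $s$ with $T=N^K$ and $N=2^b\ge2$. We write an index $0\le t<T$ as a list of $K$ digits in base $N$, most significant first, each stored in $b$ bits. Note that $s\ge bK+m$. Let $C_0$ be a sufficiently large absolute constant, let $M$ be the power of four with
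\begin{equation}\label{M}
C_0s^3N\le M<4C_0s^3N,\qquad\text{and set}\quad\gamma=M^{-3}.
\end{equation}
The exponents hidden in $M^{\cO(1)}$ are absolute. In particular, they do not depend on $K$.

We first encode the instance in a smooth function with $K+1$ levels. Each level cuts a piece of the line into $N$ parts, stores their endpoints, and passes the first unfinished part to the next level. This resembles Bennett's recursive checkpointing \cite{B89}. The levels have decreasing weights, as in \cite{K90,FGHS24}. What matters for the exponent is that the ratio $M$ of consecutive weights is only \emph{linear} in $N$, so that $M^K$ is close to $T$. Every other polynomial loss is paid once rather than $K$ times.

\subsection{A multilevel smooth function}

We fix five continuously differentiable piecewise polynomial functions with rational data. Each is constant on $(-\infty,-7]$ and on $[7,\infty)$, and they have the following properties.
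\begin{itemize}
\item $\chi:\R\to[0,1]$ equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. We write $\hat z=\chi(z)$.
\item $\omega(z)=\mathrm{dist}(z,\{0,1\})^2$ if this distance is at most $1/4$, and $\omega(z)\ge1/16$ otherwise. Also, $\omega'(z)=0$ for $|z|\ge2$.
\item $\kappa(z)=z$ on $[-2,2]$, and $|\kappa|\le3$ and $|\kappa'|\le1$ everywhere.
\item $w:\R\to[0,1]$ is nonincreasing, equals $1$ on $(-\infty,1/64]$, and equals $0$ on $[1/32,\infty)$.
\item $\psi$ is nondecreasing, equals $z$ on $[0,1/32]$, and is constant on $[1/16,\infty)$.
\end{itemize}
We also let $D(z,g)=\frac12\|z\|^2-\kappa(z)^Tg+\frac12\|g\|^2$. This equals $\frac12\|z-g\|^2$ when $\|z\|_\infty\le2$.

Let $U_t$ be the vector of the values of all wires of $\mathsf V$ on input $(t,\ell_{t+1})$. For a real vector $z$ indexed by these wires, let $\ind(z)$ and $\lab(z)$ be its index and label inputs, and let
\[
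\mathrm{viol}(z)=(z_{\rm out}-1)^2+\sum_{\text{gates }e}(z_e-1+z_{e'}z_{e''})^2,
\]
where $e'$ and $e''$ are the wires entering $e$. By the promise, $U_t$ is the only Boolean vector $z$ with $\ind(z)=t$ and $\mathrm{viol}(z)=0$.

For $1\le k\le K+1$, a \emph{job of level $k$} is a pair $(a,\ell_t)$, where $a$ is a list of $k-1$ digits and $t=(a,0,\dots,0)$. Its \emph{answer} is $U_{(a,N-1,\dots,N-1)}$. We denote the two parts of a pair by $\ind$ and $\lab$ as well. The constant $v_0=(\emptyset,\ell_0)$ is the job of level $1$, and its answer $U_{T-1}$ contains $\ell_T$.

\paragraph{Levels $k\le K$.} The variables of level $k$ are $v_k\in\R^{bk+m}$ and $N_k=N$ vectors $x_{k,1},\dots,x_{k,N}$ indexed by the wires of $\mathsf V$. Let $a_{k,1}=\ind(\hat v_{k-1})$. For $i\ge2$, let $a_{k,i}$ consist of the first $b(k-1)$ entries of $\ind(\hat x_{k,1})$. Define
\begin{align*}
r_{k,i}&=\mathbf 1^T\omega(x_{k,i})+\mathrm{viol}(\hat x_{k,i})+\|\ind(\hat x_{k,i})-(a_{k,i},i-1,N-1,\dots,N-1)\|^2,\\
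R_{k,i}&=r_{k,1}+\dots+r_{k,i},\qquad W_{k,i}=w(R_{k,i}),\qquad W_{k,0}=1,\qquad O_k=W_{k,N}\,\hat x_{k,N}.
\end{align*}
Let $J_{k,i}$ be the pair with index part $(\ind(\hat v_{k-1}),i-1)$, and with label part $\lab(\hat v_{k-1})$ if $i=1$ and $\lab(\hat x_{k,i-1})$ if $i\ge2$. Set
\[
\Phi_k=J_{k,1}+\sum_{i=1}^{N-1}W_{k,i}(J_{k,i+1}-J_{k,i}),\qquad g_{k,i}=O_{k+1}.
\]

\paragraph{Level $K+1$.} Consider the circuit $(t,\ell)\mapsto\mathsf V(t,\mathsf S(t,\ell))$, and order its $N_{K+1}\le s$ gates topologically. This level has a scalar variable $x_{K+1,i}$ for each gate. The vector $z=(\hat v_K,\hat x_{K+1})$ assigns a value to every wire of the circuit. If the wires $i'$ and $i''$ enter gate $i$, set
\[
r_{K+1,i}=\omega(x_{K+1,i})+(\hat x_{K+1,i}-1+z_{i'}z_{i''})^2,\qquad g_{K+1,i}=W_{K+1,i-1}(1-z_{i'}z_{i''}),
\]
with $R_{K+1,i}$ and $W_{K+1,i}$ defined as before. Let $O_{K+1}$ be $W_{K+1,N_{K+1}}$ times the restriction of $z$ to the wires of $\mathsf V$.

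\medskip
Since $W_{k,i}$ is nonincreasing in $i$, the vector $\Phi_k$ is a convex combination of the $J_{k,i}$. Hence all entries of $\Phi_k$ and $g_{k,i}$ lie in $[0,1]$. The smooth function is
\begin{equation}\label{F}
F=\sum_{k=1}^{K+1}M^{-k}F_k,\qquad F_k=\sum_{i=1}^{N_k}\big[\psi(R_{k,i})+\gamma D(x_{k,i},g_{k,i})\big]+D(v_k,\Phi_k),
\end{equation}
where the last term is omitted for $k=K+1$. Observe that $F_k$ depends only on $v_{k-1},x_k,v_k,x_{k+1}$. The next lemma, like the other results of this section, is proved in Section~\ref{sec:pf5} unless stated otherwise.

\begin{lemma}[{\bf Stationary points of $F$}]\label{lem:F}
\begin{enumerate}[{\rm(i)}]
\item If $z$ is a scalar variable of level $k$ and $|z|\ge3$, then $\sgn(z)M^k\partial_zF\ge2\gamma$.
\item If $|M^k\partial_zF|\le\gamma^2$ for every $k$ and every scalar variable $z$ of level $k$, then $\|x_{1,N}-U_{T-1}\|_\infty\le2\gamma$.
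\end{enumerate}
\end{lemma}

\subsection{A quadratic penalty reformulation}

We next replace each $F_k$ by a quadratic polynomial. Let $\Sigma$ consist of $\chi,\omega,\kappa,w,\psi$ and one more function of the same type that equals $z^2$ on $[-6,6]$. A \emph{network} is a function
\[
G(X)=a_0(X,h),\qquad h_j=\sigma_j(a_j(X,h)),\quad j=1,2,\dots,
\]
where $\sigma_j\in\Sigma$ and the $a_j$ are affine. The nodes $j\ge1$ are arranged in layers $1,2,\dots$, and $a_j$ involves only $X$ and nodes of lower layers. The depth is the number of layers. The size is the larger of the binary length and the sum of the absolute values of all coefficients.

Every product in \eqref{F}, apart from the terms $\|x_k\|^2$ and $\|v_k\|^2$, has factors in $[-3,3]$. Such a product can be formed from $4ab=(a+b)^2-(a-b)^2$. Therefore
\begin{equation}\label{FG}
F_k=\tfrac\gamma2\|x_k\|^2+\tfrac12\|v_k\|^2+G_k,
\end{equation}
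where $G_k$ is a network of depth $\cO(1)$ and size $M^{\cO(1)}$, and $v_{K+1}$ is absent.

Let $1/\delta$ be a positive integer, and let $t_q$ run over $\delta\mathbb Z\cap[-7,7]$. The piecewise linear interpolant of $\sigma_j$ is $\sigma_j(-7)+\sum_qc_{jq}[a-t_q]_+$, where
\[
c_{jq}=\big(\sigma_j(t_q+\delta)-2\sigma_j(t_q)+\sigma_j(t_q-\delta)\big)/\delta.
\]
The relation $y^+=[b]_+$ is expressed by the constraints $y^+-y^-=b$, $y^+y^-=0$ and $y^\pm\ge0$. As in \cite{HHL23}, we keep the cone and penalize the equalities. We introduce variables $y^\pm_{jq}\ge0$, and put
\[
\tilde h_j=\sigma_j(-7)+\sum_qc_{jq}y_{jq}^+,\qquad\tilde a_j=a_j(X,\tilde h),\qquad b_{jq}=\tilde a_j-t_q.
\]
With $\rho=\delta^{-2}$, the penalty function is the quadratic polynomial
\begin{equation}\label{Q}
Q(X,y)=a_0(X,\tilde h)+\rho\sum_{j,q}\Big[\tfrac12(y_{jq}^+-y_{jq}^--b_{jq})^2+y_{jq}^+y_{jq}^-\Big].
\end{equation}
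The bracket is a simplified form of the truncation gadget of \cite{FGHS24}. That paper also observed that penalty residuals carry out backpropagation. Here every kink is small, so we recover the gradient of $G$ itself, and the bounded depth keeps $\rho$ polynomial.

Set $\tau=\delta^4$. A variable $z\in[\underline z,\overline z]$ is called \emph{$\tau$-stationary} for a function $Q$ if
\[
\partial_zQ>\tau\ \Rightarrow\ z\le\underline z+\tau\qquad\text{and}\qquad\partial_zQ<-\tau\ \Rightarrow\ z\ge\overline z-\tau.
\]

\begin{lemma}[{\bf Gradient of the penalty function}]\label{lem:Q}
There are integers $1/\delta=M^{\cO(1)}$ and $\Lambda=M^{\cO(1)}$, with $\tau\le\gamma^2/2$, such that the following holds for each $G=G_k$ and each $\varrho\ge1$. Suppose that $\|X\|_\infty\le\varrho$, and that for every $l$ each variable $y_{jq}^\pm$ of layer $l$ is $\tau$-stationary for $Q$ on $[0,\Lambda^l\varrho]$. Then
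\[
\|\nabla_XQ(X,y)-\nabla G(X)\|_\infty\le\gamma^2/(4M).
\]
\end{lemma}

Lemmas~\ref{lem:F} and~\ref{lem:Q} lead to the reduction, which needs no complexity assumption.

\begin{theorem}[{\bf Reduction from SVL to box-constrained QP}]\label{thm:red}
Given an {\rm SVL} instance of size $s$ with $T=N^K$, one can construct in time $(sN)^C$ two quadratic box instances $(f_1,\epsilon_1)$ and $(f_2,\epsilon_2)$, with $f_1$ multilinear and
\[
\max\{\epsilon_1^{-1},\epsilon_2^{-2}\}\le T\,(Cs^3)^K(sN)^C.
\]
If $x$ is an $\epsilon_1$-KKT point of $f_1$, or if $\res(x)\le\epsilon_2$ for $f_2$, then the bits of $\ell_T$ are obtained by rounding explicit affine functions of $x$.
\end{theorem}

\subsection{Lower bounds on the running time}

\begin{assumption}\label{asp}
\begin{enumerate}[{\rm(a)}]
\item For every $\eta>0$, no bounded-error randomized algorithm decides satisfiability of {\rm CNF} formulas with $\nu$ variables in time $2^{(1-\eta)\nu}$ times a polynomial in the formula length.
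\item There exist an indistinguishability obfuscator for circuits and an injective length-doubling pseudorandom generator, both secure against polynomial-size circuits.
\end{enumerate}
\end{assumption}

\begin{remark}
Part (a) is the randomized strong exponential time hypothesis \cite{IP01} for general {\rm CNF} formulas. The notions in part (b) are recalled in Appendix~\ref{app}. Obfuscators are constructed from well-studied assumptions in \cite{JLS21}, and any one-way permutation yields the generator. Some assumption is unavoidable: if ${\rm P}={\rm NP}$, then the problems below can be solved in time $L^{\cO(1)}$.
\end{remark}

Under this assumption, following the line is essentially the fastest way to solve SVL. The proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:svl}
Under Assumption~\ref{asp}, for any fixed $K,c\ge1$ and $\eta\in(0,1)$, no randomized algorithm solves all {\rm SVL} instances with $T=N^K$ in time $s^cT^{1-\eta}$ with probability at least $2/3$.
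\end{lemma}

\begin{theorem}[{\bf Optimal exponents}]\label{thm:low}
Suppose that Assumption~\ref{asp} holds, and let $c\ge1$ and $\eta\in(0,1)$. No randomized algorithm achieves any of the following with probability at least $2/3$.
\begin{enumerate}[{\rm(i)}]
\item Find an $\epsilon$-KKT point of every multilinear quadratic box instance in time $L^c\epsilon^{-1+\eta}$.
\item Find a point with $\res(x)\le\epsilon$ for every quadratic box instance in time $L^c\epsilon^{-2+\eta}$.
\item Find a mixed $\epsilon$-Nash equilibrium of the polymatrix game of every multilinear quadratic box instance in time $L^c\epsilon^{-1+\eta}$.
\end{enumerate}
\end{theorem}

These exponents match Theorem~\ref{thm:time} and Remark~\ref{rem:meas}(iii).

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of the main result in Section~\ref{sec:opt}}\label{sec:pf3}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
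Let $y\in\cX$, $u=y-x$ and $t=\|u\|_x$. Lemma~\ref{lem:bar}(iv) at $x+u/2$ gives $\nabla B(x+u/2)^Tu\le2\vartheta$. Lemma~\ref{lem:bar}(iii) then yields
\[
\nabla B(x)^Tu\le2\vartheta-\frac{t^2}{2+t}\le2\vartheta+2-t.
\]
Hence $\nabla f(x)^T(x-y)/\mu=\nabla B(x)^Tu-\nabla\phi(x)^Tu\le2\vartheta+2\le4\vartheta$.
\end{proof}

\subsection{Proof of the main results in Section~\ref{sec:alg}}\label{sec:pf4}

Since $f$ is cubic, Lemma~\ref{lem:bar}(ii) gives
\begin{equation}\label{model}
\phi(x+u)-\phi(x)\le\nabla\phi(x)^Tu+\tfrac12u^T(A-2H)u+\tfrac16\cT[u,u,u]\qquad\text{if }\|u\|_x\le1/2.
\end{equation}
If $\|u\|_x\le1$, then $u^T\nabla^2f(x)u=f(x+u)+f(x-u)-2f(x)\le2\Delta$. Thus in steps 2--4 we have
\begin{equation}\label{U}
H\prec A\preceq UH,\qquad U=2\Delta/\mu+4.
\end{equation}

\begin{lemma}\label{lem:inner}
In step 3, all $u^j$ satisfy $\|u^j\|_A\le\beta$, and $\lambda(u^j)>1/(2\sqrt U)$ whenever step 3(b) is executed. The loop has $\cO(\log U)$ rounds. Every triple passed to step 4 is a witness.
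\end{lemma}

\begin{proof}
Write $\lambda_j=\lambda(u^j)$ and $d^j=d(u^j)$. If round $j$ is reached, then $\lambda_i\le2^{-i}\beta/3$ for $i\le j$. Hence $\|u^{j+1}\|_A\le1.1\sum_{i\le j}\lambda_i\le\beta$. Since $\nabla\phi(x+u^j)=-Ad^j-3Hu^j$, \eqref{U} gives
\[
\|\nabla\phi(x+u^j)\|_x^*\le\sqrt U\lambda_j+3\beta.
\]
So step 3(b) is executed only if $\lambda_j>1/(2\sqrt U)$, which bounds the number of rounds.

The triple of step 3(a) satisfies $|\cT[u^j,v,v]|\ge\|v\|_A^2>0$ and $\|u^j\|_A\le\beta$. It is therefore a witness.

For step 3(b), let $\bar u=(u^j+u^{j+1})/2$ and $E=\nabla B(x+u^{j+1})-\nabla B(x+u^j)-Hh^j$. By Lemma~\ref{lem:bar}(i),
\[
\|E\|_x^*\le((1-\beta)^{-2}-1)\|h^j\|_x\le3.3\beta\lambda_j.
\]
Subtracting $\nabla p(u^j)$ from $\nabla p(u^{j+1})$ gives
\[
-Ad^{j+1}=A(h^j-d^j)+\cT[\bar u,h^j]+E.
\]
Taking the inner product with $d^{j+1}$, we obtain
\[
\lambda_{j+1}^2\le(0.1+3.3\beta)\lambda_j\lambda_{j+1}+|\cT[\bar u,h^j,d^{j+1}]|.
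\]
If $\lambda_{j+1}>\lambda_j/2$, it follows that $|\cT[\bar u,h^j,d^{j+1}]|\ge0.39\lambda_j\lambda_{j+1}>0$. The product of the three $A$-norms is at most $1.1\beta\lambda_j\lambda_{j+1}$, so this triple is a witness as well.
\end{proof}

\begin{lemma}\label{lem:dec}
Every move of Algorithm 1 stays in $\rmint\cX$ and decreases $\phi$ by at least $c_0=\beta^2/108$.
\end{lemma}

\begin{proof}
All trial steps have local norm at most $1/2$, so they are strictly feasible and \eqref{model} applies. We consider the three kinds of move.

Case 1) The move is made in step 1. Averaging \eqref{model} over $u=\pm v$ gives a decrease of at least $\|v\|_x^2/2\ge1/32$.

Case 2) The move is made in step 2. Let $t=\|v\|_A\le\lambda(0)$. Then $\nabla\phi(x)^Tv=-t\lambda(0)\le-t^2$. As $(v,v,v)$ is not a witness,
\[
\phi(x+v)-\phi(x)\le-t^2/2+200t^3/6\le-t^2/3\le-c_0.
\]

Case 3) The move is made in step 4. After rescaling, $|\cT[a,b,c]|\ge200/343>1/2$. For $\varsigma\in\{\pm1\}^3$, let $v_\varsigma=\varsigma_1a+\varsigma_2b+\varsigma_3c$. The polarization identity reads
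\[
48\,\cT[a,b,c]=\sum_\varsigma\varsigma_1\varsigma_2\varsigma_3\,\cT[v_\varsigma,v_\varsigma,v_\varsigma].
\]
Since $v_{-\varsigma}=-v_\varsigma$, some $v=v_\varsigma$ has $\cT[v,v,v]\le-3$. Also $\|v\|_A\le1/2$. The linear terms cancel in the following average, and \eqref{model} gives
\[
\tfrac13\phi(x+v)+\tfrac23\phi(x-v/2)-\phi(x)\le\tfrac14\|v\|_A^2+\tfrac1{24}\cT[v,v,v]\le-\tfrac1{16}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iter}]
We have $\phi(x^0)-\inf\phi\le\Delta/\mu+B(x^0)-\min B$. Statements (i) and (iii) thus follow from Lemmas~\ref{lem:dec} and~\ref{lem:inner}.

The output $y=x+u^j$ satisfies $\|\nabla\phi(y)\|_y^*\le\frac34(1-\beta)^{-1}\le1$. Hence $\gap(y)\le\epsilon$ by Lemma~\ref{lem:gap}. Moreover, $\nabla^2f(y)/\mu+4H=A+\cT[u^j]\succ0$, and $4H\preceq5\nabla^2B(y)$ by Lemma~\ref{lem:bar}(i). Since $5\mu\le\epsilon$, statement (ii) follows.
\end{proof}

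\begin{proof}[Proof of Theorem~\ref{thm:time}]
Take $B(x)=-\sum_i\ln(x_i(1-x_i))$ and $\vartheta=2n$, and start at the center of the box, which minimizes $B$. We have $\Delta\le1$ and $|\partial_if|\le3$ on the box. Hence $\partial_i\phi<0$ if $x_i<\mu/4$, and $\partial_i\phi>0$ if $x_i>1-\mu/4$.

After each move, project $x$ onto $[\mu/4,1-\mu/4]^n$. This does not increase $\phi$. Then round $x$ to a dyadic grid of mesh $(\epsilon/n)^{\cO(1)}$ times a small constant. For a fine enough grid of this kind, $x$ stays in $[\mu/5,1-\mu/5]^n$ and $\phi$ increases by at most $c_0/2$. There are thus still $\cO(n/\epsilon)$ iterations.

At such points $A\preceq50U\mu^{-2}I$. By the lower bound on $\lambda(u^j)$ in Lemma~\ref{lem:inner}, we may obtain $h^j$ by rounding $d(u^j)$ to a grid of the same kind. All remaining operations act on rational numbers of length $L^{\cO(1)}$. Definiteness tests and curvature directions come from symmetric Gaussian elimination. Rescalings need only constant relative accuracy, and values of $\phi$ in steps 1 and 4 need only be compared to accuracy $1/100$. Each iteration therefore takes time $L^{\cO(1)}$.

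For the residual, run the method with tolerance $\epsilon^2$ and use \eqref{boxmeas}.
\end{proof}

\subsection{Proof of the main results in Section~\ref{sec:low}}\label{sec:pf5}

\begin{proof}[Proof of Lemma~\ref{lem:F}]
(i) If $|z|\ge3$, then $\chi$ and $\omega$ are constant near $z$. So $F$ depends on $z$ only through the first argument of one term $D$. Hence $M^k\partial_zF$ equals $z-\kappa'(z)g$ or $\gamma(z-\kappa'(z)g)$ for some $g\in[0,1]$, which proves (i).

(ii) We proceed in three steps. The constants $C$ below do not depend on $C_0$.

\emph{Step 1: $v_k$ is close to $\Phi_k$.} Let $z$ be an entry of $v_k$, and let $\varphi\in[0,1]$ be the matching entry of $\Phi_k$. Then
\[
M^k\partial_zF=z-\kappa'(z)\varphi+\gamma\sum_i\partial_zD(x_{k,i},O_{k+1})+M^{-1}\partial_zF_{k+1}.
\]
The gradient of $D$ in its second argument has entries bounded by $4$.

If $k<K$, then $z$ enters $R_{k+1,i}$ only through one square in $r_{k+1,1}$. Thus $|\partial_zR_{k+1,i}|\le C$ and $\|\partial_z\Phi_{k+1}\|_\infty\le CN$. Since $O_{k+2}$ does not involve $z$, we get $|\partial_zF_{k+1}|\le CsN$.

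If $k=K$, then $|\partial_zR_{K+1,i}|\le Cs$ and $|\partial_zg_{K+1,i}|\le Cs$, so $|\partial_zF_{K+1}|\le Cs^2$.

In both cases $\|\partial_zO_{k+1}\|_\infty\le Cs$. It follows that $|z-\kappa'(z)\varphi|\le Cs^2N/M\le C/(C_0s)$. For large $C_0$ this forces $|z|<2$, so $\kappa'(z)=1$ and
\begin{equation}\label{msg}
\|v_k-\Phi_k\|_\infty\le C/(C_0s)\le1/3,\qquad\kappa(v_k)=v_k.
\end{equation}

\emph{Step 2: every level receives a job.} We show by induction on $k$ that $\hat v_{k-1}$ is a job of level $k$. This is true for $k=1$. Suppose that $\hat v_{k-1}=(a,\ell)$ is a job. For $k\le K$, let
\[
u_i=U_{(a,i-1,N-1,\dots,N-1)}.
\]
For $k=K+1$, let $u_i$ be the value of gate $i$ on input $(a,\ell)$. Put $d_i=\sum_{j\le i}\|x_{k,j}-u_j\|^2$. We claim that, for every value of $x_k$,
\begin{equation}\label{Rd}
\min\{R_{k,i},d_i\}<1/16\quad\Longrightarrow\quad R_{k,i}=d_i\ \text{ and }\ \hat x_{k,j}=u_j\text{ for all }j\le i.
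\end{equation}
Indeed, suppose that $R_{k,i}<1/16$. Then all entries of $x_{k,1},\dots,x_{k,i}$ are within $1/4$ of $\{0,1\}$, so their images under $\chi$ are Boolean. The terms of $R_{k,i}$ not involving $\omega$ are then nonnegative integers, and hence vanish. The promise gives $\hat x_{k,j}=u_j$ for $k\le K$, and induction over the gates gives it for $k=K+1$. The terms with $\omega$ add up to $d_i$. If instead $d_i<1/16$, then $\hat x_{k,j}=u_j$ directly, and again $R_{k,i}=d_i$.

By \eqref{Rd}, we have $\psi(R_{k,i})=\psi(d_i)$ and $W_{k,i}=w(d_i)$ identically in $x_k$. Moreover, the factors that multiply $W_{k,i}$ in $\Phi_k$, $O_k$ and $g_{K+1,i+1}$ take their correct Boolean values whenever $W_{k,i}\ne0$. Consequently, the following hold identically in $x_k$.
\begin{itemize}
\item $O_k$ is $W_{k,N_k}$ times the answer of $(a,\ell)$.
\item If $k=K+1$, then $g_{k,i}=W_{k,i-1}u_i$.
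\item If $k\le K$, then $\Phi_k=J_1^*+\sum_{i<N}W_{k,i}(J_{i+1}^*-J_i^*)$. Here $J_i^*$ is the job of level $k+1$ with index part $(a,i-1)$, and its answer is $u_i$.
\end{itemize}
Up to terms that do not involve $x_k$, the function $M^kF$ equals
\[
\sum_i\psi(d_i)+\gamma\sum_iD(x_{k,i},g_{k,i})+D(v_k,\Phi_k)+M\gamma\sum_iD(x_{k-1,i},O_k),
\]
where nonexistent terms are dropped. Let $c_i$ be its partial derivative with respect to $W_{k,i}$, taken through the second arguments of $D$. These arguments are affine in $W_{k,i}$ with coefficients in $\{0,\pm1\}$. So \eqref{msg} gives
\[
|c_i|\le4\gamma+C/C_0+4M\gamma Ns.
\]
For large $C_0$ we therefore have $|c_i|\max|w'|\le1/2$. The number $\alpha_i=\psi'(d_i)+c_iw'(d_i)$ is then at least $1/2$ if $d_i\le1/32$, and it is nonnegative otherwise.

Let $z$ be an entry of $x_{k,j}$, and let $u$ and $g$ be the matching entries of $u_j$ and $g_{k,j}$. The chain rule gives
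\begin{equation}\label{grad}
M^k\partial_zF=2\Big(\sum_{i\ge j}\alpha_i\Big)(z-u)+\gamma(z-\kappa'(z)g).
\end{equation}
Let $p_k$ be the number of indices $i$ with $d_i\le1/32$. For $j\le p_k$ we have $\alpha_j\ge1/2$ and $|z-\kappa'(z)g|\le5/4$. Hence \eqref{grad} yields
\begin{equation}\label{close}
\|x_{k,j}-u_j\|_\infty\le2\gamma\qquad\text{for all }j\le p_k.
\end{equation}
Thus $d_i\le4\gamma^2Ns\le1/64$ for $i\le p_k$. It follows that $W_{k,i}=1$ for $i\le p_k$ and $W_{k,i}=0$ for $i>p_k$. If $k\le K$, this gives $\Phi_k=J^*_{\min\{p_k+1,N\}}$, and $\hat v_k=\Phi_k$ by \eqref{msg}. The induction is complete.

\emph{Step 3: every level returns its answer.} We show by downward induction on $k$ that $p_k=N_k$, so that $O_k$ is the answer of $\hat v_{k-1}$. Suppose that $p_k<N_k$, and let $j=p_k+1$.

We first note that $g_{k,j}=u_j$. For $k=K+1$, this holds because $W_{k,j-1}=1$. For $k\le K$, it holds because $\hat v_k=J_j^*$ and $O_{k+1}$ is the answer of this job by the induction hypothesis.

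Now consider \eqref{grad} with $g=u$. If $|z|>2$, both terms have the sign of $z$ and the second exceeds $\gamma$ in absolute value, contrary to the assumption. If $|z|\le2$, then $\gamma|z-u|\le\gamma^2$. Together with \eqref{close}, this gives $d_j\le4\gamma^2Ns\le1/64$, which contradicts the definition of $p_k$.

Hence $p_1=N$, and \eqref{close} with $k=1$ and $j=N$ proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
Let $\mathsf d=\cO(1)$ and $2\le\Omega=M^{\cO(1)}$ bound the depth and the size of all $G_k$. The functions in $\Sigma$ have bounded Lipschitz derivatives. Hence $|c_{jq}|\le C\delta$ and $\sum_q|c_{jq}|\le C$, and for all $a\in\R$,
\begin{equation}\label{interp}
\Big|\sigma_j(-7)+\sum_qc_{jq}[a-t_q]_+-\sigma_j(a)\Big|\le C\delta,\qquad\Big|\sum_{q:\,t_q\le a}c_{jq}-\sigma_j'(a)\Big|\le C\delta.
\end{equation}
For a node $j$ of layer $l$, we have $|b_{jq}|\le C\Omega\Lambda^{l-1}\varrho$. We choose an integer $\Lambda\ge C\Omega+2$, so that the upper bound on $y^\pm_{jq}$ is at least $|b_{jq}|+2$.

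Define the multiplier estimates
\[
\pi_{jq}=\rho(b_{jq}-y_{jq}^++y_{jq}^-),\qquad\pi_j=\sum_q\pi_{jq}.
\]
Differentiating \eqref{Q} gives
\begin{gather}
\frac{\partial Q}{\partial y_{jq}^+}=\rho(y_{jq}^+-b_{jq})+c_{jq}\zeta_j,\qquad\frac{\partial Q}{\partial y_{jq}^-}=\rho(y_{jq}^-+b_{jq}),\label{dy}\\
\zeta_j=\frac{\partial a_0}{\partial h_j}+\sum_{i\ge1}\pi_i\frac{\partial a_i}{\partial h_j},\qquad\nabla_XQ=\nabla_Xa_0+\sum_{i\ge1}\pi_i\nabla_Xa_i.\label{back}
\end{gather}
We claim that, if $\delta$ is small and $|\zeta_j|\le1/\delta$, then
\begin{equation}\label{node}
|\tilde h_j-\sigma_j(\tilde a_j)|\le C\delta,\qquad|\pi_j-\zeta_j\sigma_j'(\tilde a_j)|\le C\delta(1+|\zeta_j|).
\end{equation}
Put $e_q=c_{jq}\zeta_j/\rho$, so that $|e_q|\le C\delta^2<\delta/2$. If $y_{jq}^\pm$ were within $\tau$ of its upper bound, its derivative in \eqref{dy} would be positive. By $\tau$-stationarity, each derivative in \eqref{dy} is therefore at least $-\tau$, and it is at most $\tau$ unless the variable is at most $\tau$. As $\rho\ge1$ and $y\ge0$, this implies
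\[
\big|y_{jq}^+-[b_{jq}-e_q]_+\big|\le\tau,\qquad\big|y_{jq}^--[-b_{jq}]_+\big|\le\tau.
\]
With \eqref{interp}, this gives the first part of \eqref{node}. It also shows that $\pi_{jq}$ is within $2\rho\tau=2\delta^2$ of
\[
\rho\big([b_{jq}]_+-[b_{jq}-e_q]_+\big)=\theta_qc_{jq}\zeta_j.
\]
Here $\theta_q\in[0,1]$, with $\theta_q=1$ if $b_{jq}\ge\delta/2$ and $\theta_q=0$ if $b_{jq}\le-\delta/2$. At most one $q$ falls in neither case. Summing over the $\cO(1/\delta)$ values of $q$ and using \eqref{interp} proves the second part of \eqref{node}.

Now assume $\delta\le(C\Omega)^{-\mathsf d}$. The formula for $\zeta_j$ involves only multipliers of higher layers. By downward induction over the layers, \eqref{back} and \eqref{node} give $|\zeta_j|,|\pi_j|\le(C\Omega)^{\mathsf d}$. In particular, \eqref{node} holds at every node.

Let $a_j^*$ be the value of $a_j$ in the exact evaluation of $G(X)$. By upward induction, the first part of \eqref{node} gives $|\tilde a_j-a_j^*|\le\delta(C\Omega)^{\mathsf d}$. By the chain rule, $\nabla G(X)$ is produced by the recursion \eqref{back} with exact values $\zeta_j^*$ and $\pi_j^*=\zeta_j^*\sigma_j'(a_j^*)$. Since $\sigma_j'$ is bounded and Lipschitz,
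\[
|\pi_j-\pi_j^*|\le C|\zeta_j-\zeta_j^*|+\delta(C\Omega)^{2\mathsf d}.
\]
A second downward induction gives $\|\nabla_XQ-\nabla G\|_\infty\le\delta(C\Omega)^{4\mathsf d}$. A suitable $1/\delta=M^{\cO(1)}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $P_k$ be obtained from \eqref{FG} by replacing $G_k$ with its penalty function \eqref{Q}, and let $P=\sum_kM^{-k}P_k$. The new variables of $P_k$ are assigned to level $k$. We use two choices of scales: $\varrho_k=1$ for $f_1$, and $\varrho_k=M^{k/2}$ for $f_2$.

The entries of $x_k$ and $v_k$ range over $[-4\varrho_k,4\varrho_k]$. The new variables of $P_k$ range over the intervals of Lemma~\ref{lem:Q} with $\varrho=4\varrho_{k+1}$. Thus each variable $z$ of level $k$ has an interval $[\underline z,\overline z]\ni0$ of length $\Delta_z\in[\varrho_k,M^{\cO(1)}\varrho_k]$.

\emph{Claim: if for every $k$ each variable of level $k$ is $\tau$-stationary for $M^kP$, then $\|x_{1,N}-U_{T-1}\|_\infty\le2\gamma$.}

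The new variables of level $k$ occur only in $P_k$, so Lemma~\ref{lem:Q} applies to every $G_k$. An entry $z$ of $x_k$ or $v_k$ occurs only in $P_{k-1}$, $P_k$ and $P_{k+1}$. Hence
\[
|M^k\partial_z(P-F)|\le(M+1+M^{-1})\frac{\gamma^2}{4M}\le\frac{\gamma^2}2.
\]
If $M^k\partial_zP>\tau$, then $z\le-3$, and Lemma~\ref{lem:F}(i) gives $\partial_zP<0$, a contradiction. The case $M^k\partial_zP<-\tau$ is symmetric. Therefore $|M^k\partial_zF|\le\tau+\gamma^2/2\le\gamma^2$, and the claim follows from Lemma~\ref{lem:F}(ii).

It remains to construct box instances whose solutions satisfy the hypothesis of the claim. In both constructions we treat a variable $z$ of level $k$ with $M^k\partial_zP>\tau$. The other sign is symmetric.

\emph{Construction of $f_1$.} Let $c_z$ be the coefficient of $z^2$ in $P$, so that $|c_z|\le M^{-k+\cO(1)}$. Choose an integer $\bar n=M^{\cO(1)}$ such that $|c_z|\Delta_z/\bar n\le\tau M^{-k}/2$ for all $k$ and all $z$ of level $k$. Substitute
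\[
z=\underline z+\frac{\Delta_z}{\bar n}\sum_{i=1}^{\bar n}\xi_{z,i},\qquad\xi_{z,i}\in[0,1],
\]
and replace each $\xi_{z,i}^2$ by $\xi_{z,i}$. Divide by a bound $\Gamma=M^{\cO(1)}$ on the sum of the absolute values of the coefficients. The result $f_1$ is multilinear, and
\[
\frac{\partial f_1}{\partial\xi_{z,i}}=\frac{\Delta_z}{\Gamma\bar n}\Big(\partial_zP+\frac{c_z\Delta_z}{\bar n}(1-2\xi_{z,i})\Big)\ge\frac{\tau\Delta_zM^{-k}}{2\Gamma\bar n}.
\]
At an $\epsilon_1$-KKT point, \eqref{boxmeas} gives $\sum_i\xi_{z,i}\,\partial f_1/\partial\xi_{z,i}\le\epsilon_1$. Hence $z-\underline z\le2\Gamma M^k\epsilon_1/\tau$. This is at most $\tau$ for $\epsilon_1=M^{-K-C}$ with a large integer $C$.

\emph{Construction of $f_2$.} Substitute $z=\underline z+\Delta_z\xi_z$ with $\xi_z\in[0,1]$. The polynomial $M^{-k}P_k$ is quadratic, its coefficients are at most $M^{-k+\cO(1)}$ in absolute value, and its variables satisfy $|\underline z|\le\Delta_z\le M^{k/2+\cO(1)}$. Since $K\le M$, the absolute values of the coefficients of $P$ sum to at most some $\Gamma=M^{\cO(1)}$ after the substitution. Let $f_2=P/\Gamma$ and $\epsilon_2=M^{-K/2-C}$ with a large integer $C$. Then
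\[
\frac{\partial f_2}{\partial\xi_z}=\frac{\Delta_z}\Gamma\partial_zP>\frac{\tau M^{-k/2}}\Gamma>\epsilon_2.
\]
If the residual is at most $\epsilon_2$, then \eqref{boxmeas} gives $\xi_z\le\epsilon_2$. Hence $z-\underline z\le\Delta_z\epsilon_2\le\tau$.

Both constructions take time $M^{\cO(1)}$. The bound on the tolerances follows from $M^K\le(4C_0s^3)^KT$, which holds by \eqref{M}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Suppose that an algorithm as in (i) or (ii) exists. The instances of Theorem~\ref{thm:red} have length $L\le(sN)^C$, and $N=T^{1/K}$. We can therefore solve SVL in time
\[
s^{C(K+c)}\,T^{1-\eta/2+Cc/K}.
\]
For a fixed $K\ge4Cc/\eta$, this contradicts Lemma~\ref{lem:svl}. By Remark~\ref{rem:meas}(iii), an algorithm as in (iii), run with tolerance $\epsilon/n$, is an algorithm as in (i) with a larger constant $c$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

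We showed that an $\epsilon$-KKT point of a nonconvex cubic program can be found in $\cO(\epsilon^{-1})$ barrier Newton iterations. We also showed, under Assumption~\ref{asp}, that the exponent cannot be lowered even for multilinear quadratic programs over a box, and that the exponent for the projected gradient residual is exactly $2$.

The algorithm and the reduction are unconditional. Assumption~\ref{asp} enters only through Lemma~\ref{lem:svl}, and it would be desirable to prove that lemma without obfuscation. Our bounds also do not exclude savings of order $\epsilon^{-o(1)}$. Finally, the constants in Algorithm 1 were chosen to keep the proofs short, and we have not tested its practical performance.

\appendix
\section{Hardness of following a verifiable line}\label{app}

In this appendix we prove Lemma~\ref{lem:svl}. The construction and the hybrid argument are adapted from Bitansky, Paneth and Rosen \cite{BPR15}. We cut the line at a satisfying assignment of a formula, which gives the sharp exponent. Obfuscation is also combined with fine-grained hardness of satisfiability in \cite{IL25}.

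Let $\lambda$ now denote a security parameter. Two distributions are \emph{indistinguishable} if every family of circuits of size polynomial in $\lambda$ tells them apart with advantage $\lambda^{-\omega(1)}$. We use three polynomial-time primitives.
\begin{itemize}
\item An \emph{indistinguishability obfuscator} maps a circuit to a random equivalent circuit. Obfuscations of equivalent circuits of the same size are indistinguishable.
\item The \emph{generator} $\mathsf G:\{0,1\}^\lambda\to\{0,1\}^{2\lambda}$ is injective, and its value on a uniform input is indistinguishable from a uniform string.
\item A \emph{puncturable pseudorandom function} $\mathsf F:\{0,1\}^\lambda\to\{0,1\}^\lambda$ is given by a random key. For each input $j$, one can derive a punctured key that evaluates $\mathsf F$ at all other inputs. Given this key, $\mathsf F(j)$ is indistinguishable from a uniform string. Such functions exist whenever $\mathsf G$ does \cite{BW13}.
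\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:svl}]
Suppose that a solver with running time $s^cT^{1-\eta}$ exists. Let $\Psi$ be a CNF formula with $\nu$ variables and length $|\Psi|>\nu$. By adding fewer than $K$ variables, we may assume that $K$ divides $\nu$. Let $T=2^\nu$, and identify assignments with the integers $0\le t<T$. Set $\lambda=|\Psi|+\lceil T^\alpha\rceil$, where the constant $\alpha>0$ is chosen below. Sample $\mathsf F$, and define for $0\le t\le T$ the circuit
\[
\mathsf P(t,\ell)=\begin{cases}
(\text{reject},0^\lambda)&\text{if }\ell\ne\mathsf F(t),\\
(\text{accept},0^\lambda)&\text{if }\ell=\mathsf F(t),\text{ and }t=T\text{ or }t\text{ satisfies }\Psi,\\
(\text{accept},\mathsf F(t+1))&\text{otherwise}.
\end{cases}
\]
Pad $\mathsf P$ and the variants below to a common size, and let $\widetilde{\mathsf P}$ be its obfuscation. Let $\ell_0=\mathsf F(0)$, let $\mathsf S(t,\ell)$ be the second output of $\widetilde{\mathsf P}(t,\ell)$, and let $\mathsf V(t,\ell)=1$ exactly when $\widetilde{\mathsf P}(t+1,\ell)$ accepts. Run the solver for $s^cT^{1-\eta}$ steps. Declare $\Psi$ unsatisfiable if and only if the solver returns an $\ell$ such that $\widetilde{\mathsf P}(T,\ell)$ accepts.

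This procedure takes time $\lambda^{c'}T^{1-\eta}$, where $c'$ does not depend on $\alpha$. With $\alpha=\eta/(2c')$, the time is $2^{(1-\eta/2)\nu}$ times a polynomial in $|\Psi|$. To contradict Assumption~\ref{asp}(a), it remains to check correctness for large $\lambda$.

If $\Psi$ is unsatisfiable, the promise holds with $\ell_t=\mathsf F(t)$. The answer is then correct with probability at least $2/3$.

Now let $t^*$ satisfy $\Psi$. For $t^*\le j\le T$, let $\mathsf P_j$ agree with $\mathsf P$, except that it rejects all inputs with $t^*<t\le j$. Thus $\mathsf P_{t^*}=\mathsf P$. Fix $j>t^*$. On inputs with $t=j-1$, the second output of $\mathsf P_{j-1}$ is $0^\lambda$. So this circuit needs $\mathsf F(j)$ only for the test at $t=j$. We make four changes, each of which leaves the joint distribution of $\ell_0$ and the obfuscated circuit indistinguishable.
\begin{enumerate}
\item Use the key punctured at $j$, and replace the test at $t=j$ by $\mathsf G(\ell)=z$, where $z=\mathsf G(\mathsf F(j))$ is stored in the circuit. The new circuit is equivalent because $\mathsf G$ is injective.
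\item Replace $z$ by $\mathsf G(r)$ for a uniform $r$. This uses the security of $\mathsf F$. Note that $\ell_0$ can be computed from the punctured key.
\item Replace $z$ by a uniform string of length $2\lambda$. This uses the security of $\mathsf G$.
\item Replace the circuit by $\mathsf P_j$. The two are equivalent unless $z$ lies in the range of $\mathsf G$, which has probability $2^{-\lambda}$.
\end{enumerate}
There are at most $4T\le4\lambda^{1/\alpha}$ changes in total, and the procedure runs in time polynomial in $\lambda$. Its probability of answering ``unsatisfiable'' therefore changes by $\lambda^{-\omega(1)}$ when $\mathsf P$ is replaced by $\mathsf P_T$. But $\mathsf P_T$ rejects every input with $t=T$, so for $\mathsf P_T$ this probability is zero. Hence the procedure errs on satisfiable formulas with probability $\lambda^{-\omega(1)}$.
\end{proof}

\end{document}
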